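# On Schrödinger operators with purely imaginary random potentials in a large domain: Lifshitz tails and localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spectrum of $-\Delta+iV$ near the imaginary axis when $V$ takes independent, identically distributed real values on the unit cubes of $\mathbb R^n$. For every dimension and every non-degenerate law, we find the almost sure asymptotics of the leftmost eigenvalue in a large domain, with the exact constant, and we count the eigenvalues of comparable real part. The answer involves only the first Dirichlet eigenvalue of the ball and the concentration function of the law.

For a bounded, compactly supported density, and at any strength of the disorder, we prove the Lifshitz tail predicted by Silvestrov. We also prove Anderson localization near the imaginary axis: the slowly decaying part of the semigroup in $\mathbb R^n$ can be expanded in exponentially localized generalized eigenfunctions. Finally, we obtain a sharp Donsker–Varadhan law for the moments of the semigroup.

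## 1. Introduction

Let $n\ge1$, let $\Omega\subset\mathbb R^n$ be a bounded open set containing $0$, and let $\Omega_R=R\Omega$. We study the Dirichlet realization in $\Omega_R$ of
$$\mathcal A_R=-\Delta+iV,\qquad V=\omega_j\ \text{ on }\ \square_j=j+[0,1)^n,\quad j\in\mathbb Z^n. \tag{1.1}$$
The $\omega_j$ are independent, identically distributed real random variables which are not almost surely constant. We want to know how close the spectrum comes to the imaginary axis as $R\to\infty$, how many eigenvalues lie there, and what their eigenfunctions look like. No min-max principle or spectral theorem is available, and an approximate eigenfunction need not be close to a true one.

These questions govern the large time behavior of
$$\partial_t\psi-\Delta\psi+iV\psi=\mu\psi, \tag{1.2}$$
which arises in superconductivity, in magnetic resonance and in transport by shear flows.

For a slowly varying potential $RV_0(x/R)$ the problem is semiclassical. Following Almog [Al], Henry [He] estimated the leftmost eigenvalue by means of complex Airy operators and harmonic oscillators. The Airy bound was shown to be sharp under non-degeneracy assumptions in [AH, AGH], and homogeneous degenerate critical points are treated in [ABM].

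For a disordered medium, the problem has been studied in the physics literature [ML, IS, Si]. Izyumov and Simons [IS] noted that the states near the imaginary axis escape the method of optimal fluctuations. Silvestrov [Si] predicted their density, using heuristics and numerics for a strongly disordered lattice model. The rigorous work we know on non-selfadjoint random operators, such as [Da, GS, Sj, CM], concerns other questions.

Let $\lambda_1$ be the first Dirichlet eigenvalue of the unit ball $B_1$. We set
$$Q(\delta)=\sup_{v\in\mathbb R}\mathbb P(|\omega_0-v|\le\delta),\qquad q(r)=-\log Q(1/r),\qquad I(r)=|B_1|r^nq(r),$$
$$r_R=\inf\{r>0: I(r)\ge n\log R\},\qquad E_R=\lambda_1/r_R^2 .$$
Let $N_R(E)$ be the number of eigenvalues of $\mathcal A_R$ with real part at most $E$, counted with algebraic multiplicity. Our first result makes no further assumption on the law.

**Theorem 1.1.** *The following holds almost surely.*

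*(i) We have*
$$\lim_{R\to\infty}E_R^{-1}\inf\operatorname{Re}\sigma(\mathcal A_R)=1. \tag{1.3}$$
*Moreover, for each $a\in(0,1)$ and all large $R$,*
$$\sup_{\operatorname{Re}z\le aE_R}\|(\mathcal A_R-z)^{-1}\|\le C_a/E_R. \tag{1.4}$$

*(ii) For each $a>1$, we have $N_R(aE_R)=R^{\,n(1-a^{-n/2})+o(1)}$.*

If the law has a largest atom of mass $p_*$, or if it has a bounded density, then respectively
$$E_R\sim\lambda_1\Big(\frac{|B_1|\,|\log p_*|}{n\log R}\Big)^{2/n},\qquad E_R\sim\lambda_1\Big(\frac{|B_1|\log\log R}{n^2\log R}\Big)^{2/n}.$$
For real potentials, the bottom of the spectrum is determined by the lower tail of the law [DV, Sz, BK]. Here it comes from balls of radius $r$ on which $V$ is constant up to about $1/r$, at any level. This tolerance is much larger than the energy $r^{-2}$.

The next two results concern a fixed energy in arbitrarily large volumes. For them we assume:

**(H)** *The law of $\omega_0$ has a bounded density supported in $[-M,M]$.*

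**Theorem 1.2.** *Assume* (H). *Let $N^-(E)$ and $N^+(E)$ be the lower and upper limits of $|\Omega_R|^{-1}\mathbb E\,N_R(E)$ as $R\to\infty$. Then*
$$\log N^\pm(E)\sim-\tfrac12|B_1|\,(\lambda_1/E)^{n/2}\log(1/E)\qquad\text{as }E\to0^+. \tag{1.5}$$

For $n=1,2$, this is the continuum form of formulas (12) and (14) of [Si], with the same constants.

Under (H), let $\mathcal A=-\Delta+iV$ with domain $H^2(\mathbb R^n)$.

**Theorem 1.3.** *Assume* (H). *There exist $E_*,c>0$ such that, for almost every $E\in(0,E_*)$, the following holds almost surely.*

*(i) $\mathcal A$ has eigenvalues with arbitrarily small real part. Every eigenfunction $\psi$ whose eigenvalue lies in $\{\operatorname{Re}z<E\}$ satisfies $e^{c|x|}\psi\in L^2$.*

*(ii) There are finite rank projections $\Pi_k$ commuting with $\mathcal A$, whose ranges are spanned by exponentially decaying generalized eigenfunctions with eigenvalues in $\{\operatorname{Re}z<E\}$. For every compactly supported $f\in L^2$, the limit $f_E=\lim_k\Pi_kf$ exists in $L^2$, and*
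$$\|e^{-t\mathcal A}(f-f_E)\|\le C_{f,\omega}\,e^{-Et}\qquad(t\ge0). \tag{1.6}$$

Generalized eigenfunctions are meant in the algebraic sense. Part (ii) is a completeness statement, which takes the place of pure point spectrum in the selfadjoint theory.

We finally return to arbitrary laws. The semigroup $e^{-t\mathcal A}$ is then defined by the Feynman–Kac formula.

**Theorem 1.4.** *(i) Almost surely, for each $a\in(0,1)$ and all large $R$, we have $\|e^{-t\mathcal A_R}\|\le C_ae^{-aE_Rt}$ for all $t\ge0$. This fails for each $a>1$.*

*(ii) For every $p>0$, as $t\to\infty$,*
$$\log\mathbb E\,\|e^{-t\mathcal A}\mathbf 1_{\square_0}\|^p\sim-\inf_{r>0}\Big(\frac{p\lambda_1t}{r^2}+I(r)\Big). \tag{1.7}$$

Some questions are not treated here. We do not prove Theorems 1.2 and 1.3 for singular laws. We also do not show that $N^+=N^-$, or that all the eigenvalues in Theorem 1.3 are simple.

The proofs borrow several ideas. Coarse graining combined with the Faber–Krahn inequality goes back to [DV, Sz]. As in [He], local eigenvalues are found by norm resolvent convergence. Controlling resolvents through determinants is classical [GK, Sj]. The multiscale scheme is that of [FS, DK], with a Wegner estimate derived from analyticity as in [Bo, ESS]. The passage from fixed to variable energy is in the spirit of [ETV].

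Section 2 collects deterministic estimates, and Section 3 describes the regions where $V$ is nearly constant. We prove (1.4) in Section 4, study the model operator in Section 5, and finish the proof of Theorem 1.1 in Section 6. Section 7 contains the multiscale analysis, from which Theorems 1.2 and 1.3 are deduced in Section 8. Theorem 1.4 is proved in Section 9, and Section 10 gives applications.

## 2. Preliminary estimates

For a bounded open set $O$, let $\mathcal A_O$ be $-\Delta+iV$ with domain $\{u\in H_0^1(O):\Delta u\in L^2\}$. It is maximal accretive and equal to its transpose. Its resolvent is compact, so an a priori estimate is enough to prove invertibility.

Functions are extended by zero, and $\|u\|_Z$ is the norm in $L^2(Z)$. We write $\mathbf 1_j=\mathbf 1_{\square_j}$. Distances between sets or lattice points in $\mathbb R^n$ are taken in the sup norm, while the balls $B(x,r)$ are Euclidean.

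A *damping* is a selfadjoint operator $S$ with $0\le S\le2$ which commutes with every $\mathbf 1_j$. For a union $Y$ of unit cubes we use the damping
$$P_Yu=\mathbf 1_O\sum_{\square_j\subset Y}\Big(\int_{\square_j}u\Big)\mathbf 1_j .$$
Its norm is at most $1$, and its rank is at most the number of cubes of $Y$ meeting $O$.

### 2.1. Dissipation on a cube

We use two forms of the Poincaré inequality. First,
$$\|u\|^2_{\square_j}\le\|\nabla u\|^2_{\square_j}+\Big|\int_{\square_j}u\Big|^2. \tag{2.1}$$
Second, if $\mathfrak b$ is a cube of side $m$ and $Z\subset\mathfrak b$ satisfies $|Z|\ge\eta|\mathfrak b|$, then
$$\|u\|_{\mathfrak b}^2\le C\eta^{-1}\big(m^2\|\nabla u\|^2_{\mathfrak b}+\|u\|_Z^2\big). \tag{2.2}$$

**Lemma 2.1.** *For $u\in\mathcal D(\mathcal A_O)$ and $\nu\in\mathbb R$,*
$$\min(|\omega_j-\nu|,1)\,\|u\|_{\square_j}\le C\big(\|\nabla u\|_{\square_j}+\|(\mathcal A_O-i\nu)u\|_{\square_j}\big).$$

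**Proof.** Take a real $\varphi\in C_0^\infty(\square_j)$ equal to $1$ on the concentric cube of side $1/2$. The imaginary part of $\langle(\mathcal A_O-i\nu)u,\varphi^2u\rangle$ gives
$$|\omega_j-\nu|\,\|\varphi u\|^2\le C\|\varphi u\|\big(\|\nabla u\|_{\square_j}+\|(\mathcal A_O-i\nu)u\|_{\square_j}\big).$$
We conclude by (2.2). $\square$

### 2.2. Consequences of a resolvent bound

**Lemma 2.2** (Combes–Thomas estimate [CT]). *Let $S$ be a damping and $\operatorname{Re}z\le1$. If $\|(\mathcal A_O+S-z)^{-1}\|\le G$ with $G\ge1$, then*
$$\|\mathbf 1_U(\mathcal A_O+S-z)^{-1}\mathbf 1_{U'}\|\le CG\,e^{-c\operatorname{dist}(U,U')/G}.$$

**Proof.** Taking real parts gives $\|\nabla(\mathcal A_O+S-z)^{-1}\|\le2G$. Let $\rho$ be the function $\operatorname{dist}(\cdot,U')$, mollified at scale $1$. For $0<a\le1$, conjugation by $e^{a\rho}$ adds to $\mathcal A_O+S$ an operator of norm $O(a)$ from $H^1$ to $L^2$. For $a=c/G$, a Neumann series bounds the conjugated resolvent by $2G$. $\square$

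Let $T$ be maximal accretive, with $\|(T-z)^{-1}\|\le G$ for $\operatorname{Re}z\le E$, where $E>0$. The quantitative Gearhart–Prüss theorem of [HS] gives $\|e^{-tT}\|\le2GE(1-e^{-Et})^{-1}e^{-Et}$. Since also $\|e^{-tT}\|\le1$, we get
$$\|e^{-tT}\|\le(3+4GE)\,e^{-Et}. \tag{2.3}$$

### 2.3. Determinants

If $F$ has rank at most $N$, then by [GK, Ch. IV–V]
$$|\det(1+F)|\le(1+\|F\|)^N,\qquad\|(1+F)^{-1}\|\le\frac{(1+\|F\|)^N}{|\det(1+F)|}. \tag{2.4}$$
Let $T=\mathcal A_O+S$. In the resolvent set of $T+P_Y$, the zeros of
$$d(z)=\det\big(1-P_Y(T+P_Y-z)^{-1}\big)$$
are the eigenvalues of $T$, with their algebraic multiplicities [Ka, IV §6]. Since $1/d(z)=\det(1+P_Y(T-z)^{-1})$, accretivity gives
$$|d(z)|\ge(1+|\operatorname{Re}z|^{-1})^{-\operatorname{rank}P_Y}\qquad(\operatorname{Re}z<0). \tag{2.5}$$

**Lemma 2.3.** *Let $\alpha\in(0,1)$ and $Z\ge1$. Let $h$ be holomorphic in the disc $D(z_0,\rho)$, with $|h|\le e^Z$, and suppose that $|h|\ge e^{-Z}$ at some point of $D(z_0,\alpha\rho)$. Then $h$ has at most $C_\alpha Z$ zeros in $D(z_0,\frac{1+\alpha}2\rho)$. For $\epsilon\le1/2$, we have $|h|\ge\epsilon^{C_\alpha Z}$ at every point of $D(z_0,\alpha\rho)$ whose distance to these zeros is at least $\epsilon\rho$.*

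**Proof.** Jensen's formula bounds the number of zeros. Divide $h$ by their Blaschke product in the intermediate disc. Harnack's inequality bounds the quotient from below by $e^{-CZ}$ in $D(z_0,\alpha\rho)$. Each Blaschke factor has modulus at least $\epsilon/2$ at the points considered. $\square$

## 3. Coarse graining of the potential

The function $q$ is nondecreasing, its limit lies in $(0,\infty]$, and $q(2r)\le q(r)+\log2$. Hence $q(br)\sim q(r)$ for every $b>0$, and for large $r$
$$I(br)\sim b^nI(r),\qquad cr^n\le I(r)\le Cr^n\log r. \tag{3.1}$$
From now on $r$ is a large integer. We choose $\eta=\eta(r)\to0$ so slowly that
$$\eta\ge1/\log r,\qquad q(\eta r/4)\sim q(r)\sim q(2r/\eta^2).$$
We set $m=\lfloor\eta r\rfloor$ and $D=e^{\sqrt r}$.

### 3.1. Quiet blocks and clusters

The *blocks* are the cubes $x+[0,m)^n$ with $x\in m\mathbb Z^n$. A block is *quiet* if there is $\nu\in\mathbb R$ such that at least $(1-\eta)m^n$ of its unit cubes satisfy $|\omega_j-\nu|\le1/m$. Let $X$ be the union of the quiet blocks. We join two quiet blocks when their distance is at most $D$, and call the resulting components *clusters*.

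If a block $\mathfrak b$ is not quiet, then Lemma 2.1 and (2.2) give, for every $\nu\in\mathbb R$,
$$\|u\|_{\mathfrak b}^2\le C\eta r^2\big(\|\nabla u\|^2_{\mathfrak b}+\|(\mathcal A_O-i\nu)u\|^2_{\mathfrak b}\big). \tag{3.2}$$

**Lemma 3.1.** *Uniformly in $w>0$, a given block belongs to a cluster of volume at least $w$ with probability at most $\exp(-(1-o(1))\,w\,q(r))$.*

**Proof.** In a quiet block, $k=\lceil(1-\eta)m^n\rceil$ of the variables lie within $2/m$ of one of them. This has probability at most
$$\binom{m^n}{k}Q(2/m)^{k-1}=\exp\big(-(1-o(1))m^nq(r)\big).$$
At most $(CD^n)^{2l}$ connected families of $l$ blocks contain the given block, and $\log D=o(m^n)$. We conclude by independence, with $l=\lceil w/m^n\rceil$. $\square$

### 3.2. Islands

Let $\delta=\eta^2/(2r)$. Choose a closed interval $J$ of length $2\delta$ with $\mathbb P(\omega_0\in J)=Q(\delta)$, and put $v=\mathbb E(\omega_0\mid\omega_0\in J)$.

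For $x_0\in m\mathbb Z^n$, let $\mathcal B$ be the union of the blocks contained in $B(x_0,r)$. We call $\mathcal B$ an *island* if both of the following hold:

1. Along each row of unit cubes of $\mathcal B$ parallel to the first axis, all partial sums of $\omega_j-v$, starting from the left end, have modulus at most $\eta/r$.
2. No quiet block outside $\mathcal B$ lies within distance $D$ of $\mathcal B$.

Condition 1 makes every block of $\mathcal B$ quiet, so an island is a cluster. It also implies
$$V-v=\partial_{x_1}F\ \text{ in }\mathcal B,\qquad|F|\le\eta/r. \tag{3.3}$$

**Lemma 3.2.** *$\mathcal B$ is an island with probability at least $\exp(-(1+o(1))I(r))$.*

**Proof.** Let $g(x)=(1-\eta^2x^2)_+^2$, and let $\xi$ be a centered variable with $|\xi|\le1$. We claim that
$$\mathbb E\,g(x+\xi)\ge(1-8\eta^2)g(x).$$
If $|x|\ge1+(\sqrt3\eta)^{-1}$, then $g$ is convex on $[x-1,x+1]$ and Jensen's inequality applies. Otherwise $g(x)\ge1/4$, and we use $g''\ge-4\eta^2$.

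By iteration, a walk with $l$ such independent steps stays in $[-1/\eta,1/\eta]$ with probability at least $(1-8\eta^2)^l$. Apply this along each row to the variables $(\omega_j-v)/(2\delta)$, conditioned on $\omega_j\in J$. Condition 1 then has probability at least $((1-8\eta^2)Q(\delta))^{|\mathcal B|}$. Condition 2 is independent of it, and its probability tends to $1$ by Lemma 3.1. $\square$

**Lemma 3.3.** *Fix $\beta>0$ and $\varepsilon\in(0,1)$, and let $\mathbb B_\beta=B(0,e^{\beta I(r)/n})$. Almost surely, for all large $r$:*

*(a) Every cluster meeting $\mathbb B_\beta$ has volume at most $(\beta+\varepsilon)|B_1|r^n$.*

*(b) At most $e^{(\beta-1+2\varepsilon)I(r)}$ unit cubes meeting $\mathbb B_\beta$ belong to clusters of volume larger than $(1-\varepsilon)|B_1|r^n$.*

*(c) If $\beta>1+\varepsilon$, there are at least $e^{(\beta-1-\varepsilon)I(r)}$ islands with $B(x_0,r)\subset\mathbb B_\beta$.*

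**Proof.** Each statement fails with probability at most $e^{-cI(r)}$, so the Borel–Cantelli lemma applies. For (a) and (b), this follows from Lemma 3.1 and Markov's inequality. For (c), take the centers on a sublattice of $m\mathbb Z^n$ with spacing between $3D$ and $4D$. This gives $e^{(\beta-o(1))I(r)}$ independent trials, and we use Lemma 3.2 and Chebyshev's inequality. $\square$

To apply the lemma in $\Omega_R$, we fix $a>0$ and take
$$r=\lfloor r_R/\sqrt a\rfloor,\qquad\beta=a^{n/2}. \tag{3.4}$$
By (3.1), $n\log R\sim\beta I(r)$. Thus $\mathbb B_{\beta-\varepsilon}\subset\Omega_R\subset\mathbb B_{\beta+\varepsilon}$ for large $R$. Also $aE_R\le\lambda_1r^{-2}=(a+o(1))E_R$.

## 4. Lower bound for the leftmost eigenvalue

**Proposition 4.1.** *Fix $b>0$ and $0<\lambda<\lambda_1/b^2$. Let $S\ge P_Y$ be a damping, and let $\operatorname{Re}z\le\lambda r^{-2}$. Let $U$ be the union of the cubes $\square_j\subset X\setminus Y$ which meet $O$ and satisfy $|\omega_j-\operatorname{Im}z|\le1$. Suppose that $|U\cap\mathfrak c|\le|B_1|(br)^n$ for every cluster $\mathfrak c$. Then, for large $r$,*
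$$\|(\mathcal A_O+S-z)^{-1}\|\le Cr^2 .$$
*The constant and the threshold for $r$ do not depend on $O$, $S$, $Y$, $z$ or $\omega$.*

**Proof.** Fix $\theta>0$ with $\lambda+\theta<\lambda_1/b^2$. Suppose that $\|u\|=1$ and $\|(\mathcal A_O+S-z)u\|\le\theta r^{-2}$. Taking real parts gives $\operatorname{Re}z\ge-\theta r^{-2}$ and
$$\|\nabla u\|^2+\langle Su,u\rangle\le(\lambda+\theta)r^{-2}.$$
In particular $\|(\mathcal A_O-i\operatorname{Im}z)u\|\le C/r$. We apply (3.2) outside $X$, (2.1) on $Y$, and Lemma 2.1 on the remaining cubes outside $U$. This yields $\|u\|^2_{U^c}\le C\eta$.

Let $\lambda(K)$ be the bottom of the spectrum of $-\Delta+K\mathbf 1_{B_1^c}$. It increases to $\lambda_1$ as $K\to\infty$. If $|Z|\le|B_1|(br)^n$, Schwarz symmetrization gives
$$\lambda(K)\|w\|^2\le(br)^2\|\nabla w\|^2+K\|w\|_{Z^c}^2\qquad(w\in H^1(\mathbb R^n)).$$
We take $Z=U\cap\mathfrak c$ and $w=\chi_{\mathfrak c}u$, where the functions $\chi_{\mathfrak c}=(1-2\operatorname{dist}(\cdot,\mathfrak c)/D)_+$ have disjoint supports. Summing over the clusters,
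$$\lambda(K)(1-C\eta)\le b^2\big(\sqrt{\lambda+\theta}+2r/D\big)^2+CK\eta .$$
This is false once $K$, and then $r$, are large. $\square$

Taking $Y=X$ makes $U$ empty. Hence, for every fixed $\lambda$ and large $r$,
$$\|(\mathcal A_O+P_X-z)^{-1}\|\le Cr^2\qquad(\operatorname{Re}z\le\lambda r^{-2}). \tag{4.1}$$

**Proof of (1.4).** Let $a<1$ and use (3.4). By Lemma 3.3(a), the proposition applies in $\Omega_R$ with $S=0$, some $b<1$, and $\lambda=\lambda_1$. $\square$

## 5. The model operator near an island

Let $\lambda_2$ be the second Dirichlet eigenvalue of $B_1$, and let $\phi_r$ be the normalized Dirichlet ground state of $B(x_0,r)$.

**Proposition 5.1.** *Fix $0<\varepsilon<\lambda_2-\lambda_1$. Let $\mathcal B$ be an island with $B(x_0,r)\subset O$. For large $r$, the operator $\mathcal A_O+P_{X\setminus\mathcal B}$ has exactly one eigenvalue in $D(iv+\lambda_1r^{-2},\varepsilon r^{-2})$, and it is algebraically simple. Its Riesz projection differs by $o(1)$ in norm from the orthogonal projection onto $\phi_r$. These statements are uniform in $O$ and $\omega$.*

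**Proof.** Put $T=\mathcal A_O+P_{X\setminus\mathcal B}-iv$, and let $u=(r^2T+1)^{-1}g$ with $\|g\|\le1$. Taking real parts gives
$$\|u\|^2+r^2\|\nabla u\|^2+r^2\langle P_{X\setminus\mathcal B}u,u\rangle\le1.$$
Hence $\|(\mathcal A_O-iv)u\|\le C/r$. By (3.2) and (2.1), $\|u\|^2_{\mathcal B^c}\le C\eta$.

Rescale unitarily so that $B(x_0,r)$ becomes $B_1$. Consider any sequence of such data with $r\to\infty$ and $g_r\rightharpoonup g$. The functions $u_r$ are bounded in $H^1(\mathbb R^n)$, and their mass outside $B_1$ tends to zero. They are therefore precompact in $L^2$, and every limit $u$ belongs to $H^1_0(B_1)$.

Any $\varphi\in C_0^\infty(B_1)$ is supported in the rescaled island for large $r$. By (3.3), the rescaled potential there is the derivative of a function bounded by $\eta$. After an integration by parts, its contribution to the equation tested against $\varphi$ is $O(\eta)$. Thus $(-\Delta+1)u=g$ in $B_1$.

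Since the limiting resolvent is compact, this proves that the rescaled operator $(r^2T+1)^{-1}$ converges in norm to $(-\Delta_{B_1}+1)^{-1}\oplus0$. The statement follows from the stability of isolated eigenvalues [Ka, IV §3]. $\square$

## 6. Counting the eigenvalues

### 6.1. Upper bound for the counting function

Fix $\varepsilon\in(0,1)$. Let $Y$ be the union of the unit cubes which meet $\Omega_R$ and belong to clusters of volume larger than $(1-\varepsilon)|B_1|r^n$. We claim that, for large $r$ and all $R$,
$$N_R(\lambda_1r^{-2})\le Cr^2(\log r)\,|Y|. \tag{6.1}$$

For $k\in\mathbb Z$, let $Y_k$ consist of the cubes of $Y$ with $|\omega_j-k|\le2$. Apply Proposition 4.1 with $b=(1-\varepsilon)^{1/n}$ and some $\lambda>\lambda_1$. It bounds $(\mathcal A_R+P_{Y_k}-z)^{-1}$ by $Cr^2$ when $\operatorname{Re}z\le\lambda r^{-2}$ and $|\operatorname{Im}z-k|\le1$. If $Y_k$ is empty, this region contains no eigenvalue.

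Otherwise, consider the determinant of Section 2.3 in the discs
$$D\big(i\nu-r^{-2},(\lambda+1)r^{-2}\big),\qquad|\nu-k|\le1/2 .$$
By (2.4) and (2.5), Lemma 2.3 applies with $Z=C|Y_k|\log r$. Choose $\alpha$ so that $\alpha(\lambda+1)>\lambda_1+1$. Then $Cr^2$ of the inner discs cover the rectangle $0\le\operatorname{Re}z\le\lambda_1r^{-2}$, $|\operatorname{Im}z-k|\le1/2$. Since $\sum_k|Y_k|\le5|Y|$, we obtain (6.1).

### 6.2. Lower bound for the counting function

Let $a>1$, use (3.4), and fix a small $\varepsilon>0$. At most $CR^n$ clusters meet $\Omega_R$, and each has volume at most $Cr^n$. Many of them may resonate with a given island, so we count their eigenvalues together.

Put $G_0(z)=(\mathcal A_R+P_X-z)^{-1}$, and consider
$$K(z)=1-P_XG_0(z)\quad\text{on}\quad\bigoplus_{\mathfrak c}L^2(\mathfrak c\cap\Omega_R).$$
The zeros of $\det K$ are the eigenvalues of $\mathcal A_R$. The diagonal blocks of $K$ are $K_{\mathfrak c}=1-P_{\mathfrak c}G_0$, and the zeros of $\det K_{\mathfrak c}$ are the eigenvalues of $\mathcal A_R+P_{X\setminus\mathfrak c}$.

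By (4.1), (2.4) and (2.5), Lemma 2.3 applies to each $\det K_{\mathfrak c}$ in $D(iv-r^{-2},2(\lambda_1+2)r^{-2})$, with $\alpha=1/2$ and $Z=Cr^n\log r$. We take $\epsilon=R^{-2n}$. The radii of the exceptional discs, over all clusters, then add up to $o(r^{-2})$. So some circle $\Gamma$ with center $iv+\lambda_1r^{-2}$ and radius in $[\varepsilon r^{-2},2\varepsilon r^{-2}]$ avoids them all. Since $\log R\le Cr^n\log r$, (2.4) gives
$$\|K_{\mathfrak c}(z)^{-1}\|\le\exp(r^C)\qquad(z\in\Gamma).$$

By Lemma 2.2, the off-diagonal part of $K$ has norm at most $CR^nr^2e^{-cD/r^2}$, which is $o(\exp(-r^C))$. The linear homotopy from $K$ to its diagonal part therefore stays invertible on $\Gamma$. By the argument principle, $\det K$ and $\prod_{\mathfrak c}\det K_{\mathfrak c}$ have the same number of zeros inside $\Gamma$.

By Proposition 5.1, every island with $B(x_0,r)\subset\Omega_R$ contributes one zero. Lemma 3.3(c) then gives
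$$N_R\big((\lambda_1+2\varepsilon)r^{-2}\big)\ge e^{(\beta-1-2\varepsilon)I(r)}. \tag{6.2}$$

**End of the proof of Theorem 1.1.** By (6.1) and Lemma 3.3(b), $N_R(aE_R)\le e^{(\beta-1+4\varepsilon)I(r)}$. Moreover
$$e^{(\beta-1)I(r)}=R^{\,n(1-a^{-n/2})+o(1)}.$$
Use this bound and (6.2) for rational $a$ and $\varepsilon$. Since $N_R$ is monotone and the exponent is continuous in $a$, part (ii) follows. Together with (1.4), it gives (1.3). $\square$

## 7. Multiscale analysis

In this section and the next we assume (H). We fix a large integer $r_0$ and set
$$E_0=r_0^{-2},\quad L_0=r_0^{10},\quad\gamma=r_0^{-3},\quad\gamma_L=\gamma+L^{-1/3},\quad\tau=1/20.$$
Throughout this section, $z$ is fixed with $\operatorname{Re}z\le E_0$. All estimates are uniform in $z$.

### 7.1. Good points

For $x\in\mathbb Z^n$, let $\Lambda_L(x)$ be the interior of $\bigcup_{|y-x|\le L}\square_y$, and let $\partial_L(x)=\Lambda_L(x)\setminus\Lambda_{L-3}(x)$.

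A *background* is a deterministic pair $(O,W)$, where $O\subset\mathbb R^n$ is open and $W$ is a union of unit cubes. Put $H=-\Delta+iV+\tau\mathbf 1_W$, and let $G_{L,x}$ be its Dirichlet resolvent at $z$ in $O\cap\Lambda_L(x)$. A resolvent which does not exist is given infinite norm. We say that $x$ is *$L$-good* if
$$\|G_{L,x}\|\le e^{\sqrt L},\qquad\|\mathbf 1_xG_{L,x}\mathbf 1_{\partial_L(x)}\|\le e^{-\gamma_LL}. \tag{7.1}$$

Let $\theta_x$ be a cutoff with bounded derivatives, equal to $1$ on $\Lambda_{L-2}(x)$ and supported in $\Lambda_{L-1}(x)$. Caccioppoli's inequality gives
$$\|[\Delta,\theta_x]u\|\le C\big(\|u\|_{\partial_L(x)}+\|(H-z)u\|_{\partial_L(x)}\big). \tag{7.2}$$
For $u$ in the domain of $H$ in $O$, we have
$$\mathbf 1_xu=\mathbf 1_xG_{L,x}\theta_x(H-z)u-\mathbf 1_xG_{L,x}[\Delta,\theta_x]u. \tag{7.3}$$
If $x$ is $L$-good, the last term has norm at most $Ce^{-\gamma_LL}\|u\|_{\Lambda_L(x)}$. This follows by applying (7.2) on the range of $G_{L,x}\mathbf 1_x$ and transposing.

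### 7.2. A Wegner estimate

**Lemma 7.1.** *Let $0<\beta\le1/2$ and $L_0\le\ell\le L^{\beta/(10n)}$, with $L$ large depending on $\beta$. Suppose that, for every background, each point fails to be $\ell$-good with probability at most $L^{-n-1}$. Then, for every background and every $x_0$,*
$$\mathbb P\big(\|G_{L,x_0}\|>e^{L^\beta}\big)\le\exp(-L^{\beta/5}).$$

**Proof.** We may replace $O$ by $O\cap\Lambda_L(x_0)$. Put $K=\lfloor L^{\beta/4}\rfloor$.

*Step 1: damping the bad regions.* Call a point $x$ of $\Lambda_L(x_0)$ *defective* if it is not $\ell$-good for $(O,W\cup Y)$, for some union $Y$ of cubes of the grid $\ell\mathbb Z^n$. Only a bounded number of choices of $Y\cap\Lambda_\ell(x)$ matter, so this has probability at most $CL^{-n-1}$. These events are independent for points more than $2\ell$ apart.

Outside an event of probability at most $e^{-K}$, the defective points therefore lie within distance $2\ell$ of fewer than $K$ points. There is then a union $Y$ of at most $CK$ grid cubes which contains $\Lambda_\ell(x)$ for every defective $x$.

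For $(O,W\cup Y)$, every point is $\ell$-good. For non-defective points this holds by definition. For defective ones the whole box is damped, and we use accretivity and Lemma 2.2. Summing (7.3) over $x$ gives
$$\|T_0^{-1}\|\le e^{2\sqrt\ell},\qquad T_0=\mathcal A_O+\tau\mathbf 1_{W\cup Y}-z. \tag{7.4}$$
There are at most $L^{CK}$ possible sets $Y$. We fix one, and estimate the probability of the event $\mathcal E$ that (7.4) holds and $\|G_{L,x_0}\|>e^{L^\beta}$. We may assume that $Y_0=Y\setminus W$ is not empty, since otherwise $\mathcal E$ is empty.

*Step 2: removing the damping.* Take a configuration in $\mathcal E$, and add the same number $s$ to all the variables of $Y_0$. Then $H-z$ becomes
$$T(s)=T_0+(is-\tau)\mathbf 1_{Y_0}.$$
Let $Y'$ consist of the unit cubes within distance $\ell$ of $Y$. There are at most $N=CK\ell^n$ of them. By (2.1), the operator $T_1=T_0+P_{\mathbb R^n}$ satisfies $\|T_1^{-1}\|\le2$. The resolvent identity gives $\mathbf 1_{Y_0}T_0^{-1}=F_0+F_1$, where
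$$F_0=\mathbf 1_{Y_0}T_1^{-1}\big(1+P_{\mathbb R^n\setminus Y'}T_0^{-1}\big),\qquad F_1=\mathbf 1_{Y_0}T_1^{-1}P_{Y'}T_0^{-1}.$$
Lemma 2.2 and (7.4) give $\|F_0\|\le3$. The operator $F_1$ has rank at most $N$ and norm at most $2e^{2\sqrt\ell}$. Hence
$$h(s)=\det\Big(1+(is-\tau)\big(1+(is-\tau)F_0\big)^{-1}F_1\Big)$$
is holomorphic for $|s|<2\tau$. By (2.4),
$$h(-i\tau)=1,\qquad|h|\le e^{CN\sqrt\ell},\qquad\|T(s)^{-1}\|\le e^{CN\sqrt\ell}/|h(s)|.$$

Apply Lemma 2.3 with $\alpha=3/4$ and $\epsilon=\exp(-L^{\beta/2})$, noting that $N\sqrt\ell\le CL^{2\beta/5}$. We get $\|T(s)^{-1}\|\le e^{L^\beta}$ for all $s\in[-\tau,\tau]$ outside a set of measure $CN\sqrt\ell\,\epsilon$.

This holds around every configuration of $\mathcal E$. So, within the support of the law, each line of direction $\mathbf 1_{Y_0}$ meets $\mathcal E$ in a set of parameters of measure at most $CN\sqrt\ell\,\epsilon$. By Fubini's theorem and (H), $\mathbb P(\mathcal E)\le C^N\epsilon$. The total probability is at most $e^{-K}+L^{CK}C^N\epsilon\le\exp(-L^{\beta/5})$. $\square$

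### 7.3. The induction

**Proposition 7.2.** *If $r_0$ is large enough, then for $L>L_0^{20n}$ and every background, each point is $L$-good with probability at least $1-\exp(-L^{1/20})$.*

**Proof.** Let $p=40n(n+1)$. We show by induction that the probability of failure is at most $L^{-p}$ for all $L\ge L_0$. The induction step will give the stronger bound.

First let $L_0\le L\le L_0^{20n}$, and use Section 3 with $r=r_0$. By Lemma 3.1, with probability at least $1-L^{-p}$ no quiet block meets $\Lambda_L(x)$. Proposition 4.1 then gives $\|G_{L,x}\|\le Cr_0^2$, and Lemma 2.2 gives decay at rate $c/r_0^2\gg\gamma_L$. Thus $x$ is $L$-good.

Now let $L>L_0^{20n}$ and, by translation, $x=0$. Put
$$\ell=\lfloor L^{1/(20n)}\rfloor,\quad K=\lfloor L^{1/8}\rfloor,\quad w=\lceil L^{3/5}\rceil,\quad\gamma'=\gamma+\tfrac12\ell^{-1/3}.$$
By the induction hypothesis and Lemma 7.1 with $\beta=1/2$, the following two properties hold outside an event of probability at most $\exp(-L^{1/20})$:

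- For each integer $\rho\le L$, the resolvent in $O\cap\Lambda_\rho(0)$ has norm at most $e^{\sqrt L}$.
- The points of $\Lambda_L(0)$ which are not $\ell$-good lie within distance $2\ell$ of fewer than $K$ points.

Let $u=G_{L,0}\mathbf 1_{\partial_L(0)}g$ with $\|g\|=1$, and put $\Phi(\rho)=\max_{|y|\le\rho}\|\mathbf 1_yu\|$. There are at most $K+1$ disjoint integer intervals $[a,b]\subset[0,L-3]$, of total length at least $L-CK\ell$, such that every $y$ with $|y|\in[a,b]$ is $\ell$-good. For $|y|\in[a,b-\ell]$, (7.3) gives
$$\|\mathbf 1_yu\|\le e^{-\gamma'\ell}\max_{|y'-y|\le\ell}\|\mathbf 1_{y'}u\|.$$
Iterating until this range is left, we get
$$\|\mathbf 1_yu\|\le e^{-\gamma'(|y|-a)}\Phi(a)+e^{-\gamma'(b-\ell-|y|)}\Phi(b).$$

Suppose that $b-a\ge3w$. We use the resolvent in $O\cap\Lambda_{a+w}(0)$, together with (7.2) and the last inequality, to obtain
$$\Phi(a)\le e^{2\sqrt L}\big(e^{-\gamma'w}\Phi(a)+e^{-\gamma'(b-a-2w)}\Phi(b)\big).$$
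Since $\gamma w\ge3\sqrt L$, the first term can be absorbed. Thus $\Phi(a)\le e^{Cw-\gamma'(b-a)}\Phi(b)$, and this is trivially true for the shorter intervals as well. We chain these inequalities, using that $\Phi$ is nondecreasing and bounded by $e^{\sqrt L}$. This gives
$$\|\mathbf 1_0u\|\le e^{CKw-\gamma'L}\le e^{-\gamma_LL}. \qquad\square$$

## 8. Localization and the Lifshitz tail

### 8.1. Estimates valid at all energies

Fix an open set $O$ and a center $x_0\in\mathbb Z^n$. For large $k$ we put
$$L=L_k=2^k,\qquad\ell=L/64,\qquad\delta_k=\exp(-L_k^{1/100}).$$
Let $O_k=O\cap\Lambda_{L_k}(x_0)$ and $A_k=\mathcal A_{O_k}$, and write $G_k(z)=(A_k-z)^{-1}$.

The *small operators* at scale $k$ are the realizations of $-\Delta+iV$ in $O_i\cap\Lambda_\ell(x)$, for $i\in\{k,k+1\}$ and $|x-x_0|\le2L$. Let $\Sigma_k^{\rm in}$ be the union of their spectra over $|x-x_0|\le L/4$. Let $\Sigma_k^{\rm out}$ be the union over $|x-x_0|\ge L/3$. Finally, set
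$$\mathcal R=\{-1\le\operatorname{Re}z\le E_0/2,\ |\operatorname{Im}z|\le M+1\}.$$

**Lemma 8.1.** *Each of these operators has at most $CL^n$ eigenvalues in $\{\operatorname{Re}z\le E_0\}$. Moreover, uniformly in $O$ and $x_0$, there is an event $\mathcal G_k$ of probability at least $1-\exp(-L^c)$ on which:*

*(a) If $z\in\mathcal R$ and $\operatorname{dist}(z,\sigma(A_k))\ge\delta_k$, then $\|G_k(z)\|\le3e^{\sqrt L}$.*

*(b) If $z\in\mathcal R$ is at distance at least $\delta_k$ from the spectrum of a small operator, then that operator satisfies (7.1) at scale $\ell$, up to a factor $3$.*

*(c) The distance from $\Sigma_k^{\rm in}\cap\{\operatorname{Re}z\le E_0\}$ to $\Sigma_k^{\rm out}$ is at least $\delta_k^{1/2}$.*

**Proof.** Use the determinant of Section 2.3 with $Y=\mathbb R^n$. By (2.1), it is holomorphic and bounded by $e^{CL^n}$ for $\operatorname{Re}z<1/2$. Lemma 2.3, in the discs $D(-1+i\nu,3/2)$, gives the eigenvalue count. With (2.4), it also bounds the resolvent by $\exp(L^C)$ when $\operatorname{Re}z\le E_0$ and $z$ is at distance at least $\delta_k/2$ from the spectrum.

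For each operator, consider the set of $z$ within $\delta_k$ of $\mathcal R$ at which (7.1) fails. Put $p_k=\exp(-\frac12\ell^{1/20})$. By Proposition 7.2, Fubini's theorem and Markov's inequality, this set has area at most $p_k$, except with probability $Cp_k$.

The logarithms of the two norms in (7.1) are subharmonic off the spectrum. We average them over $D(z,\delta_k/2)$. The exceptional set contributes at most $L^Cp_k\delta_k^{-2}\le1$, which proves (a) and (b).

The sets $\Sigma^{\rm in}_k$ and $\Sigma^{\rm out}_k$ depend on disjoint families of variables. Condition on the first family, and apply Lemma 7.1 with $\beta=1/200$ to each outer small operator, at each point of $\Sigma_k^{\rm in}\cap\{\operatorname{Re}z\le E_0\}$. A resolvent of norm at most $\delta_k^{-1/2}$ excludes eigenvalues at distance less than $\delta_k^{1/2}$. A union bound gives (c). $\square$

### 8.2. Following eigenvalues through the scales

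We call a finite set $S\subset\sigma(A_k)$ *admissible* at scale $k$ if
$$\operatorname{dist}(S,\sigma(A_k)\setminus S)>3\delta_k,\qquad\operatorname{dist}(\lambda,\Sigma_k^{\rm in})\le\delta_k^{2/3}\quad\text{for all }\lambda\in S.$$
The second condition will be checked as follows. On $\mathcal G_k$, let $\psi$ be a normalized eigenfunction of $A_k$, or of $\mathcal A$ when $O=\mathbb R^n$, with eigenvalue $\lambda\in\mathcal R$. By (b) and (7.3),
$$\|\psi\|_{\Lambda_{L/4}(x_0)}\ge1/2\quad\Longrightarrow\quad\operatorname{dist}(\lambda,\Sigma_k^{\rm in})<\delta_k. \tag{8.1}$$

**Lemma 8.2.** *Let $k$ be large, and assume $\mathcal G_k\cap\mathcal G_{k+1}$. Let $S\subset\{\operatorname{Re}z\le E_0/3\}$ be admissible at scale $k$. Then*
$$S'=\{\lambda\in\sigma(A_{k+1}):\operatorname{dist}(\lambda,S)<\delta_k\}$$
*is admissible at scale $k+1$. The Riesz projections $\Pi$ of $A_k$ for $S$, and $\Pi'$ of $A_{k+1}$ for $S'$, satisfy $\|\Pi'-\Pi\|\le e^{-cL_k}$.*

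**Proof.** Let $\mathbf 1_{\rm out}$ be the sum of the $\mathbf 1_x$ with $|x-x_0|\ge L/3$. Let $\chi$ be the cutoff $\theta_{x_0}$ at scale $L$. By (c), property (b) applies to all the outer small operators whenever $\operatorname{dist}(z,S)\le2\delta_k$.

Suppose that $\delta_k\le\operatorname{dist}(z,S)\le2\delta_k$, and let $g=(A_{k+1}-z)u$. From (7.3), and then from (a) and (7.2), we get
$$\|\mathbf 1_{\rm out}u\|\le e^{\sqrt L}\|g\|+e^{-cL}\|u\|,\qquad\|\chi u\|\le Ce^{\sqrt L}\big(\|g\|+\|\mathbf 1_{\rm out}u\|\big).$$
Hence $\|G_{k+1}(z)\|\le e^{3\sqrt L}$. In particular, $S'$ is at distance at least $\delta_k>3\delta_{k+1}$ from the rest of $\sigma(A_{k+1})$. Both projections are given by integrals over the boundary $\Gamma$ of the $\delta_k$-neighborhood of $S$.

Let $i\in\{k,k+1\}$. On $\Gamma$, formula (7.3) writes $\mathbf 1_{\rm out}G_i(z)$ as a function holomorphic inside $\Gamma$, plus a term $O(e^{-cL})$. Therefore
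$$\|\mathbf 1_{\rm out}\Pi\|+\|\mathbf 1_{\rm out}\Pi'\|\le e^{-cL}. \tag{8.2}$$
The eigenfunctions for $S'$ are thus concentrated in $\Lambda_{L_{k+1}/4}(x_0)$. By (8.1), $S'$ is admissible.

We have $A_{k+1}\Pi'=\Pi'A_{k+1}\Pi'$ and $\|A_{k+1}\Pi'\|\le e^{4\sqrt L}$. So (7.2) and (8.2) give $\|[\Delta,\chi]\Pi'\|\le e^{-cL}$. Now integrate over $\Gamma$ the identity
$$G_k\chi\Pi'-\chi G_{k+1}\Pi'=G_k[\Delta,\chi]\Pi'G_{k+1}.$$
Using (8.2), we obtain $\Pi\Pi'=\Pi'+O(e^{-cL})$. Exchanging the two operators gives $\Pi'\Pi=\Pi+O(e^{-cL})$. Both projections are equal to their transposes, so the last relation also reads $\Pi\Pi'=\Pi+O(e^{-cL})$. The estimate follows. $\square$

Suppose that $\mathcal G_i$ holds for all $i\ge k$, and that $S\subset\{\operatorname{Re}z\le E_0/4\}$ is admissible at scale $k$. We can then iterate the lemma. The successive projections $\Pi^{(i)}$ converge in norm to a projection $\Pi^{(\infty)}$ of the same rank, and
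$$\|\Pi^{(\infty)}-\Pi^{(i)}\|\le Ce^{-cL_i}\qquad(i\ge k). \tag{8.3}$$
All the eigenvalues involved stay within $2\delta_k$ of $S$.

If $O$ is bounded, the sequence is eventually constant, and $\Pi^{(\infty)}$ is a Riesz projection of $\mathcal A_O$.

If $O=\mathbb R^n$, then $(A_i+1)^{-1}\to(\mathcal A+1)^{-1}$ strongly. So $\Pi^{(\infty)}$ commutes with $(\mathcal A+1)^{-1}$, and $(A_i+1)^{-1}\Pi^{(i)}$ converges in norm to $(\mathcal A+1)^{-1}\Pi^{(\infty)}$. The range of $\Pi^{(\infty)}$ is therefore spanned by generalized eigenfunctions of $\mathcal A$, with eigenvalues within $2\delta_k$ of $S$. They decay exponentially by (8.3), because the range of $\Pi^{(i)}$ is supported in $\Lambda_{L_i}(x_0)$.

### 8.3. Proof of Theorem 1.2

Under (H) we have $q(r)\sim\log r$. The right-hand side of (1.5) is thus equivalent to $-I(\sqrt{\lambda_1/E})$.

Taking expectations in (6.1) and using Lemma 3.1, we get for large $r$
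$$N^+(\lambda_1r^{-2})\le e^{-(1-2\varepsilon)I(r)}.$$

For the lower bound, let $O=\Omega_R$ and $B(x_0,r)\subset O$. Choose $k$ with $D/4<L_k\le D/2$. The probability that some $\mathcal G_i$ with $i\ge k$ fails is at most $\exp(-D^c)$. This is negligible compared with the bound of Lemma 3.2. So, with probability at least $e^{-(1+o(1))I(r)}$, there is an island $\mathcal B$ centered at $x_0$ and all these events hold.

In that case no other cluster meets $O_k$. Proposition 5.1 gives a simple eigenvalue $\lambda$ of $A_k$ with $\operatorname{Re}\lambda\sim\lambda_1r^{-2}$, at distance at least $cr^{-2}$ from the rest of the spectrum. By (8.1), the set $\{\lambda\}$ is admissible.

By (8.3), $\mathcal A_R$ has a simple eigenvalue within $2\delta_k$ of $\lambda$, whose eigenfunction has more than half of its mass in $\mathcal B$. Distinct islands therefore give distinct eigenvalues. Summing over $c(R/D)^n$ centers gives
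$$N^-\big((\lambda_1+\varepsilon)r^{-2}\big)\ge e^{-(1+o(1))I(r)}.$$
We conclude by monotonicity and (3.1). $\square$

### 8.4. Proof of Theorem 1.3

Let $O=\mathbb R^n$ and $E_*=E_0/4$.

*Proof of (i).* Almost surely, for all large $r$, the ball $\mathbb B_2$ contains an island, by Lemma 3.3(c). By the Borel–Cantelli lemma, all the events $\mathcal G_i$ with $L_i>D/4$ and center in $\mathbb B_2$ also hold for large $r$. The argument of Section 8.3 then gives an eigenvalue of $\mathcal A$ with real part $(\lambda_1+o(1))r^{-2}$.

From now on $x_0=0$. Almost surely, $\mathcal G_k$ holds for all large $k$. Let $\mathcal A\psi=\lambda\psi$, with $\|\psi\|=1$ and $\operatorname{Re}\lambda<E_*$. For large $k$, (8.1) and (c) show that $\operatorname{dist}(\lambda,\Sigma_k^{\rm out})\ge\delta_k$. By (b) and (7.3), $\|\mathbf 1_x\psi\|\le e^{-cL_k}$ for $L_k/3\le|x|\le L_k$. This proves (i).

*Proof of (ii).* The set $\sigma(A_k)\cup\Sigma_k^{\rm in}$ has at most $L_k^C$ points in $\{\operatorname{Re}z\le E_0\}$. By Fubini's theorem and the Borel–Cantelli lemma, almost every $E\in(0,E_*)$ has the following property. Almost surely, for large $k$, this set is at distance at least $\delta_k^{1/2}$ from the line $\operatorname{Re}z=E$. We fix such an $E$.

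Let $f$ have compact support and norm $1$, and let $k$ be large. Suppose that $z\in\mathcal R$ and $\operatorname{dist}(z,\Sigma_k^{\rm in})\ge\delta_k$. For $i\in\{k,k+1\}$, the transpose of (7.3) gives
$$G_i(z)f=\sum_{|x|\le L/4}\theta_xG_{\ell,x}(z)\mathbf 1_xf+O\big(e^{-cL}\|G_i(z)\|\big). \tag{8.4}$$
The sum does not depend on $i$. By (a), $G_k(z)f$ therefore converges uniformly on the segment $\{\operatorname{Re}z=E\}\cap\mathcal R$.

Let $\widetilde\Pi_k$ be the Riesz projection of $A_k$ for $\{\operatorname{Re}z<E\}$. It is an integral over the boundary of $\mathcal R\cap\{\operatorname{Re}z\le E\}$. On the other three sides of this rectangle, the resolvents have norm at most $1$ and converge strongly. Hence $\widetilde\Pi_kf$ has a limit $f_E$.

Next, write $e^{-tA_k}(1-\widetilde\Pi_k)f$ as a Dunford integral over the boundary of the half-strip $\{\operatorname{Re}z\ge E,\ |\operatorname{Im}z|\le M+1\}$. For $t\ge1$ its norm is at most $C_{f,\omega}e^{-Et}$, uniformly in large $k$. Letting $k\to\infty$ gives (1.6).

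It remains to construct $\Pi_k$. Divide $\sigma(A_k)\cap\{\operatorname{Re}z<E\}$ into chains, by joining points at distance at most $3\delta_k$. Each chain has diameter at most $CL^n\delta_k$. Let $S_k$ be the union of the chains which come within $2\delta_k$ of $\Sigma_k^{\rm in}$. This set is admissible, and we let $\Pi_k$ be the limiting projection obtained from it in Section 8.2. Its range has the required properties.

On the $\delta_k$-neighborhood of any other chain, the sum in (8.4) is holomorphic. By (a), these chains contribute only $O(e^{-cL})$ to $\widetilde\Pi_kf$. With (8.3), this gives $\|\Pi_kf-\widetilde\Pi_kf\|\to0$. $\square$

## 9. Semigroup estimates

We now prove Theorem 1.4, without assuming (H). The bound in (i) follows from (1.4) and (2.3). Its failure for $a>1$ follows from (1.3), by applying the semigroup to an eigenfunction.

For (ii), let $O=B(0,t)$. By the Feynman–Kac formula, $|(e^{-t\mathcal A}-e^{-t\mathcal A_O})\mathbf 1_j|$ is dominated by the same expression for $V=0$. Hence
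$$\|(e^{-t\mathcal A}-e^{-t\mathcal A_O})\mathbf 1_j\|\le Ce^{-ct}\qquad(j\in B(0,t/2)). \tag{9.1}$$
Choose $\rho=\rho(t)$ with $\rho^2I(\rho)\sim t$. By (3.1), the infimum in (1.7) is equivalent to $\kappa I(\rho)$, where
$$\kappa=\min_{b>0}\big(p\lambda_1b^{-2}+b^n\big).$$
Note that $\log t\ll I(\rho)\ll t$.

*Upper bound.* Take $r=\lfloor\rho\rfloor$, and let $|B_1|(\zeta r)^n$ be the largest volume of a cluster meeting $O$. For fixed $b>0$, Lemma 3.1 gives
$$\mathbb P(\zeta>b)\le e^{-(b^n-o(1))I(\rho)}.$$
On the event $\{\zeta\le b\}$, Proposition 4.1 and (2.3) give
$$\|e^{-t\mathcal A_O}\|\le e^{-(\lambda_1b^{-2}-o(1))I(\rho)}.$$
Divide the range of $\zeta$ into intervals of length $\varepsilon$ up to $1/\varepsilon$, and use $\|e^{-t\mathcal A_O}\|\le1$ beyond. Letting $\varepsilon\to0$ and using (9.1), we bound the expectation in (1.7) by $e^{-(\kappa-o(1))I(\rho)}$.

*Lower bound.* Take $r=\lfloor b\rho\rfloor$, where $b$ is the minimizer, and suppose that there is an island $\mathcal B$ centered at $0$. Since $D\gg t$, no other cluster meets $O$. Let $\lambda$ and $\Pi$ be the eigenvalue and projection of $\mathcal A_O$ given by Proposition 5.1.

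We have $\|P_{\mathcal B}\phi_r-\phi_r\|\to0$, so $\|\Pi P_{\mathcal B}\phi_r\|\ge1/2$. Hence $\|\Pi\mathbf 1_j\|\ge cr^{-n/2}$ for some $\square_j\subset\mathcal B$. For this $j$,
$$\|e^{-t\mathcal A_O}\mathbf 1_j\|\ge\|\Pi\|^{-1}e^{-t\operatorname{Re}\lambda}\|\Pi\mathbf 1_j\|\ge e^{-(\lambda_1b^{-2}+o(1))I(\rho)}.$$
The variables $\|e^{-t\mathcal A}\mathbf 1_j\|$ all have the same law. Summing over $\square_j\subset\mathcal B$, and using (9.1) and Lemma 3.2, we get
$$|\mathcal B|\;\mathbb E\|e^{-t\mathcal A}\mathbf 1_0\|^p\ge e^{-(\kappa+o(1))I(\rho)}. \qquad\square$$

## 10. Applications

**The stability threshold.** Consider (1.2) in $\Omega_R$ with Dirichlet conditions and $\mu=aE_R$. By Theorems 1.1 and 1.4, almost surely and for large $R$, the zero solution is exponentially stable if $a<1$ and unstable if $a>1$. Replacing $V$ by $gV$, with $g\ne0$ fixed, replaces $q(r)$ by the equivalent function $q(|g|r)$. To leading order, the threshold is therefore independent of the strength of the potential. This contrasts with the factor $|g|^{2/3}$ found in [Al, He] for potentials without critical points.

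**The spin echo.** Let spins start in $\square_0$ and diffuse in the random field $V$, with a refocusing pulse at time $t$. The echo measured in $\square_0$ at time $2t$ is
$$\langle e^{-t\mathcal A^*}e^{-t\mathcal A}\mathbf 1_0,\mathbf 1_0\rangle=\|e^{-t\mathcal A}\mathbf 1_0\|^2 .$$
By (1.7), the logarithm of its mean is of order $-t^{n/(n+2)}$ if the law has an atom. It is of order $-t^{n/(n+2)}(\log t)^{2/(n+2)}$ for any bounded density, including the Gaussian one. This is slower than the exponential decay found in [ML] for the mean magnetization in a Gaussian field.

## References

[Al] Y. Almog, The stability of the normal state of superconductors in the presence of electric currents, *SIAM J. Math. Anal.* 40 (2008).

[AGH] Y. Almog, D. S. Grebenkov, B. Helffer, On a Schrödinger operator with a purely imaginary potential in the semiclassical limit, *Comm. Partial Differential Equations* 44 (2019).

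[AH] Y. Almog, R. Henry, Spectral analysis of a complex Schrödinger operator in the semiclassical limit, *SIAM J. Math. Anal.* 48 (2016).

[ABM] V. Arnaiz, J.-F. Bony, L. Michel, Semiclassical Schrödinger operators with purely imaginary potential, arXiv:2607.07301.

[BK] M. Biskup, W. König, Long-time tails in the parabolic Anderson model with bounded potential, *Ann. Probab.* 29 (2001).

[Bo] J. Bourgain, An approach to Wegner's estimate using subharmonicity, *J. Stat. Phys.* 134 (2009).

[CT] J.-M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators, *Comm. Math. Phys.* 34 (1973).

[CM] J.-C. Cuenin, K. Merz, Random Schrödinger operators with complex decaying potentials, arXiv:2201.04466.

[Da] E. B. Davies, Spectral theory of pseudo-ergodic operators, *Comm. Math. Phys.* 216 (2001).

[DV] M. D. Donsker, S. R. S. Varadhan, Asymptotics for the Wiener sausage, *Comm. Pure Appl. Math.* 28 (1975).

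[DK] H. von Dreifus, A. Klein, A new proof of localization in the Anderson tight binding model, *Comm. Math. Phys.* 124 (1989).

[ESS] A. Elgart, M. Shamis, S. Sodin, Localisation for non-monotone Schrödinger operators, *J. Eur. Math. Soc.* 16 (2014).

[ETV] A. Elgart, M. Tautenhahn, I. Veselić, Localization via fractional moments for models on $\mathbb Z$ with single-site potentials of finite support, *J. Phys. A* 43 (2010).

[FS] J. Fröhlich, T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, *Comm. Math. Phys.* 88 (1983).

[GK] I. C. Gohberg, M. G. Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, AMS, 1969.

[GS] I. Goldsheid, S. Sodin, Real eigenvalues in the non-Hermitian Anderson model, arXiv:1707.02181.

[HS] B. Helffer, J. Sjöstrand, From resolvent bounds to semigroup bounds, arXiv:1001.4171.

[He] R. Henry, On the semi-classical analysis of Schrödinger operators with purely imaginary electric potentials in a bounded domain, arXiv preprint (2014).

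[IS] A. V. Izyumov, B. D. Simons, Optimal fluctuations and tail states of non-Hermitian operators, *Phys. Rev. Lett.* 83 (1999).

[Ka] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1976.

[ML] P. P. Mitra, P. Le Doussal, Long-time magnetization relaxation of spins diffusing in a random field, *Phys. Rev. B* 44 (1991).

[Si] P. G. Silvestrov, "Lifshitz tails" and extended states in an imaginary random potential, arXiv:cond-mat/0008118.

[Sj] J. Sjöstrand, Eigenvalue distribution for non-self-adjoint operators with small multiplicative random perturbations, arXiv:0802.3584.

[Sz] A.-S. Sznitman, *Brownian Motion, Obstacles and Random Media*, Springer, 1998.
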